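\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\pz}{\partial_\zeta}
\newcommand{\un}{\mathbf 1}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cl}[prop]{Claim}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf Travelling waves in similarity variables and anomalous blow-up rates for a Sobolev subcritical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the ODE exponent does not always give the blow-up rate in backward light cones for the focusing wave equation between the conformal and the Sobolev powers. In three space dimensions, for every $p\in(3,5)$ outside a discrete set, we construct real-valued solutions whose supremum over the section of a light cone grows like $(T-t)^{-\frac2{(p-1)(1-\beta)}}$, for infinitely many $\beta>0$. The vertex of the cone is a characteristic point of a new kind: the blow-up surface has no corner there, but a light-like tangent plane. In similarity variables, these solutions are chains of solitons which never decouple and travel at the constant speed $\beta$. The chains move because, above the conformal power, some self-similar profiles have a negative friction coefficient.
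\end{abstract}

{\bf MSC Classification}: 35L05, 35L71, 35B44, 35C06, 35C07.

{\bf Keywords}: Semilinear wave equation, blow-up rate, superconformal power, characteristic point, multi-soliton.

\section{Introduction}
This paper deals with real-valued solutions of the Cauchy problem
\begin{equation}\label{equ}
\partial_t^2u=\Delta u+f(u),\qquad (u,\partial_tu)(0)=(u_0,u_1)\in H^1\times L^2(\R^3),
\end{equation}
where $f(u)=|u|^{p-1}u$. The power is superconformal and Sobolev subcritical:
\begin{equation}\label{condp}
3<p<5,\qquad\mbox{that is,}\qquad a\equiv\frac2{p-1}\in\Big(\frac12,1\Big).
\end{equation}
A non-global solution lives on a maximal influence domain $\{0\le t<T(x)\}$, with $T$ a $1$-Lipschitz function (see Alinhac \cite{A}, and \cite{KSV} for existence and uniqueness in cones). A point $x_0$ is called non-characteristic when $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$ for some $\delta_0<1$, and characteristic otherwise. One compares $u$ with the ODE solution $\kappa_0(T-t)^{-a}$, where $\kappa_0^{p-1}=a(a+1)$, through the similarity variables
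\begin{equation}\label{defw}
w_{x_0}(y,s)=(T(x_0)-t)^au(x,t),\quad y=\frac{x-x_0}{T(x_0)-t},\quad s=-\log(T(x_0)-t).
\end{equation}

Up to the conformal power, the equation for $w_{x_0}$ has a Lyapunov functional (Antonini and Merle \cite{AM}, Merle and Zaag \cite{MZ05}). With it, Merle and Zaag \cite{MZ03,MZ05,MZ05b} proved that the ODE gives the blow-up rate at non-characteristic points. In one space dimension they also described all characteristic points \cite{MZ12,MZ12b} (see also C\^ote and Zaag \cite{CZ}):\\
- $w_{x_0}$ splits into $k\ge2$ stationary solutions, whose mutual distances grow like $\log s$;\\
- the supremum of $|u|$ in the light cone exceeds the ODE rate only by a power of $|\log(T(x_0)-t)|$;\\
- the blow-up curve has a corner.\\
In higher dimensions and for subconformal $p$, they determined the dynamics near the Lorentz transforms of $\kappa_0$ \cite{MZ16}, and constructed a characteristic point with four decoupled solitons and a pyramidal blow-up surface \cite{MZ18}. Zaag \cite{Z} surveys this program.

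Much less is known in the range \eqref{condp}, where that functional is lost. Killip, Stovall and Vi\c san \cite{KSV}, then Hamza and Zaag \cite{HZ13,HZ25}, obtained upper bounds which are larger than the ODE rate by a power of $T(x_0)-t$. At non-characteristic points, Kaabi \cite{K} recently proved the ODE bound for solutions which are assumed to stay close to explicit profiles. To our knowledge, no solution of \eqref{equ} with a Sobolev subcritical power was known to blow up with an exponent other than $a$. We construct such solutions, and all three features listed above fail for them.

\begin{thm}[Blow-up with an anomalous exponent]\label{th}
There is a set $\mathcal P\subset(3,5)$, with no accumulation point in $(3,5)$, such that for every $p\in(3,5)\setminus\mathcal P$ the following holds for a sequence of numbers $\beta>0$ tending to $0$. Equation \eqref{equ} has a solution with compactly supported data in $H^2\times H^1(\R^3)$ such that $T(0)=1$ and, for some $C>0$:

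\noindent(i) {\bf (Blow-up rate)} For $t$ close to $1$ and $s$ large,
\[
\frac1C(1-t)^{-\frac a{1-\beta}}\le\|u(t)\|_{L^\infty(|x|<1-t)}\le C(1-t)^{-\frac a{1-\beta}},\qquad
\|w_0(s)\|_{H^1(|y|<1)}\ge\frac1Ce^{\frac{a\beta}{1-\beta}s}.
\]
(ii) {\bf (Profile)} $w_0$ is a travelling wave: for some continuous $V\not\equiv0$ and all $y=(y_1,y')$ in the unit ball,
\[
w_0(y,s)=(1-y_1^2)^{-\frac a2}\,V\Big(\arg\tanh y_1+\frac\beta2\log(1-y_1^2)-\beta s,\ \frac{y'}{\sqrt{1-y_1^2}}\Big).
\]
Moreover, $|w_0(y,s)|\le C(1-y_1)^{-\frac a{1+\beta}}e^{-\frac{a\beta}{1+\beta}s}$.

\noindent(iii) {\bf (Blow-up surface)} $T(x)=1-x_1+O(|x|^{1+\beta})$ as $x\to0$. In particular, $0$ is a characteristic point at which $T$ is differentiable.
\end{thm}

\begin{nb}
For a single value of $p$, infinitely many blow-up exponents thus occur. In the light cone, $u$ is invariant under a group which combines dilations and Lorentz boosts. The ratio $\beta$ of the two is not given by scaling, but by a nonlinear eigenvalue problem. This is self-similarity of the second kind in the sense of Barenblatt \cite{Ba}.
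\end{nb}
\begin{nb}
The theorem does not decide whether the ODE rate holds at all \emph{non-characteristic} points, a question which remains open (see \cite{K}). As in one dimension, the large values of $u$ lie near the boundary of the cone. We do not know whether $\mathcal P$ is empty, and we claim no stability.
\end{nb}

Here is the mechanism. A stationary solution in similarity variables can be moved by Lorentz boosts. Moving it at a small speed $\beta$ requires a force $\mu\beta$, and we call $\mu$ its friction. For $p<3$, dissipation makes $\mu$ positive, and solitons which repel each other drift apart. For $p>3$, the constant $\kappa_0$ keeps a positive friction, but we show that radial profiles with many zeros have a negative one. A chain made of both kinds, with almost zero mean friction, can then travel as a rigid body under its internal forces alone. This recalls the runaway pair of a positive and a negative mass described by Bondi \cite{Bo}.

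We build the chain by a Lyapunov--Schmidt reduction with a large number of bumps, in the spirit of the elliptic constructions of Malchiodi \cite{Ma} and of Musso, Pacard and Wei \cite{MPW}. The reduced equations are a travelling version of the first order Toda system of \cite{MZ12}, with frictions of both signs. Three difficulties have to be overcome:\\
- the PDE for travelling waves is not elliptic in the light cone, so we replace it by an integral equation with a positive kernel;\\
- at main order the reduced equations do not determine $\beta$, which is selected by a retardation effect of relative size $\beta|\log\beta|$ accumulating along the chain;\\
- we need a non-degenerate profile of negative friction. Radial profiles have been studied in \cite{KW,BBMW,Sh}, among others. We obtain their non-degeneracy by continuation from $p=5$.

\medskip

The proof takes three sections and an appendix:\\
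- Section \ref{secint} introduces the integral equation and the friction;\\
- Section \ref{secchain} constructs the travelling waves;\\
- Section \ref{secblow} derives Theorem \ref{th};\\
- Appendix \ref{app} contains the analysis of radial profiles.

\section{An integral formulation for travelling waves}\label{secint}
From now on we translate time, so that the data are given at $t=-1$ and the blow-up point is the origin of space-time. The parameter $\beta$ is always small in terms of $p$. We often use the identity $ap=a+2$.

\subsection{The retarded operator on a cylinder}
We locate a point $P$ by $\xi=-t-x_1$, $\eta=-t+x_1$ and $x'=(x_2,x_3)$, and set
\[
\CC=\{|x|\le-t\}\setminus\{0\},\qquad \Phi_\lambda(\xi,\eta,x')=(\lambda^{1+\beta}\xi,\lambda^{1-\beta}\eta,\lambda x')\quad(\lambda>0).
\]
Since $\Phi_\lambda$ is a dilation composed with a boost, $u\mapsto\lambda^au\circ\Phi_\lambda$ preserves equation \eqref{equ}. We call $u$ \emph{invariant} if it is fixed by all these maps. In the interior of $\CC$, this means that
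\begin{equation}\label{ansatz}
u=\sigma^{-a}V(\zeta,z),\qquad\sigma=\sqrt{\xi\eta},\quad\zeta=\tfrac12\log\tfrac\eta\xi+\beta\log\sigma,\quad z=\frac{x'}\sigma,
\end{equation}
with $V$ defined on the cylinder $\Sigma=\R\times\{z\in\R^2,\ |z|\le1\}$.

The retarded inverse of $\partial_t^2-\Delta$ is $\GG F(x,t)=\frac1{4\pi}\int F(x+X,t-|X|)\frac{dX}{|X|}$. In our coordinates it reads
\begin{equation}\label{kirch}
\GG F(\xi,\eta,x')=\frac14\int_\xi^\infty\!\!\int_\eta^\infty\!\!\int_{S^1}F\Big(\bar\xi,\bar\eta,x'+\sqrt{(\bar\xi-\xi)(\bar\eta-\eta)}\,\omega\Big)d\omega\,d\bar\eta\,d\bar\xi,
\end{equation}
where $d\omega$ has mass $1$. Putting $\bar\xi=\xi e^{2m_1}$ and $\bar\eta=\eta e^{2m_2}$, we find $\GG(\sigma^{-a-2}g)=\sigma^{-a}G_\beta g$, with
\begin{equation}\label{defG}
\begin{gathered}
G_\beta g(\zeta,z)=\int_0^\infty\!\!\int_0^\infty\!\!\int_{S^1}e^{-a(m_1+m_2)}g(\bar\zeta,\bar z)\,d\omega\,dm_1dm_2,\\
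\bar\zeta=\zeta+(1+\beta)m_2-(1-\beta)m_1,\qquad\bar z=e^{-m_1-m_2}z+\chi\,\omega,
\end{gathered}
\end{equation}
and $\chi=\sqrt{(1-e^{-2m_1})(1-e^{-2m_2})}$. Hence $u=\GG f(u)$ in the cone if and only if
\begin{equation}\label{eqV}
V=G_\beta f(V)\quad\mbox{on }\Sigma.
\end{equation}
All functions on $\Sigma$ will be continuous and radial in $z$. We write $\|\cdot\|$ for the supremum norm, and
\[
\langle g,h\rangle=\int_\Sigma gh\,(1-|z|^2)^{a-1}d\zeta\,dz.
\]

\begin{lem}[Properties of $G_\beta$]\label{lemG}$ $\\
(i) $G_\beta$ preserves positivity and commutes with translations in $\zeta$. If $g$ depends only on $\zeta$, then
\[
G_\beta g(\zeta)=\int k_\beta(h)g(\zeta+h)dh,\qquad k_\beta(h)=\frac1{2a}\min\big(e^{-\frac{ah}{1+\beta}},e^{\frac{ah}{1-\beta}}\big),
\]
and $G_\beta$ acts as the inverse of $a^2-2a\beta\pz-(1-\beta^2)\pz^2$.\\
(ii) The functions $G_\beta g$ with $\|g\|\le1$ are uniformly equicontinuous, and $\beta\mapsto G_\beta$ is continuous in operator norm.\\
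(iii) $G_0$ is symmetric for $\langle\cdot,\cdot\rangle$.
\end{lem}
\begin{proof}
(i) This is read off from \eqref{defG}.

(ii) The kernel of $G_\beta$ at $(\zeta,z)$ is the image of a fixed finite measure with smooth density under the analytic map $(m_1,m_2,\omega)\mapsto(\bar\zeta,\bar z)$. Where $\omega\cdot z=0$, the Jacobian of this map is $\pm\chi[(1+\beta)\partial_{m_1}\chi+(1-\beta)\partial_{m_2}\chi]\neq0$. It is therefore nonzero almost everywhere. Up to an arbitrarily small mass, the measure is thus a finite sum of smooth pieces, each compactly supported in an open set where the map is a diffeomorphism. This stays true for nearby $(\zeta,z,\beta)$. Changing variables in each piece shows that the kernel is continuous in $(\zeta,z,\beta)$ for the total variation norm. The continuity is uniform, by compactness in $(z,\beta)$ and translation invariance.

(iii) Let $\beta=0$. Write $P=\tau q$, with $\tau=\sqrt{t^2-|x|^2}=\sigma\sqrt{1-|z|^2}$ and $q$ in the hyperbolic space $\mathbb H^3$, whose volume element is $dq=(1-|z|^2)^{-2}d\zeta dz$. The backward light cone of $P$ is $\{\bar\tau=\tau e^{d}\}$, where $d=d(q,\bar q)$ is the hyperbolic distance. On the past of $P$, the kernel of $\GG$ is $\frac1{2\pi}\delta(\tau^2+\bar\tau^2-2\tau\bar\tau\cosh d)\,\bar\tau^3d\bar\tau d\bar q$. Integrating in $\bar\tau$, and setting $b=1-a$ and $\tilde g=(1-|z|^2)^{1+a/2}g$, we get
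\begin{equation}\label{hyp}
\langle g,G_0h\rangle=\iint\tilde g(q)\,\Gamma_b(d)\,\tilde h(\bar q)\,dq\,d\bar q,\qquad\Gamma_\nu(d)=\frac{e^{\nu d}}{4\pi\sinh d}.
\end{equation}
This expression is symmetric.
\end{proof}

\subsection{Solitons and their friction}
By a \emph{profile} we mean a radial function $w\not\equiv0$, of class $C^2$ on the closed unit ball, such that $|t|^{-a}w(x/|t|)$ solves the wave equation in $\CC$. Its boundary value $w(1)$ is nonzero (see Appendix \ref{app}). Through \eqref{ansatz} with $\beta=0$, a profile corresponds to the \emph{soliton}
\[
W(\zeta,z)=(\cosh\zeta)^{-a}\,w\Big(\tanh\zeta,\frac z{\cosh\zeta}\Big).
\]
Kirchhoff's formula with initial time tending to $-\infty$ gives $W=G_0f(W)$. The function $W$ is even in $\zeta$, and $W\sim c(W)e^{-a|\zeta|}$ at infinity, where $c(W)=2^aw(1)$. With $g=f(W)$, we also have
\begin{equation}\label{decW}
|W|+|\pz W|\le Ce^{-a|\zeta|},\qquad|g|+|\nabla g|+|\pz^2g|\le Ce^{-(a+2)|\zeta|}.
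\end{equation}
The constant profile $\kappa_0$ gives the soliton $K=\kappa_0(\cosh\zeta)^{-a}$.

\begin{defi}[Friction and non-degeneracy]
The friction of a soliton $W$ is
\[
\mu(W)=\frac d{d\beta}\big\langle\pz f(W),G_\beta f(W)\big\rangle\Big|_{\beta=0}.
\]
We call $W$ non-degenerate if every bounded solution of $\phi=G_0(f'(W)\phi)$, continuous and radial in $z$, is a multiple of $\pz W$.
\end{defi}
By item (i) of Lemma \ref{lemG}, $\partial_\beta G_\beta|_{\beta=0}=2a\pz G_0^2$ on functions of $\zeta$. Hence
\begin{equation}\label{muK}
\mu(K)=2a\langle\pz K,\pz K\rangle>0.
\end{equation}

\begin{prop}[Solitons of negative friction]\label{propneg}
The soliton $K$ is non-degenerate. For all $p\in(3,5)$ outside a set $\mathcal P$ with no accumulation point in $(3,5)$, there is a non-degenerate soliton $W^*$ with $\mu(W^*)<0$.
\end{prop}
\begin{proof}
The proof occupies Appendix \ref{app}.
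\end{proof}

The next lemma shows that a moving soliton does not act in the same way on its two neighbors.

\begin{lem}[Interaction of moving solitons]\label{lemint}
There is $c_0>0$ such that for any solitons $W,\bar W$ and $L\ge1$, with $g=f(W)$ and $\bar g=f(\bar W)$,
\begin{align}
\langle\pz g,G_\beta g\rangle&=\beta\mu(W)+O(\beta^2),\label{self}\\
\langle\pz g,G_\beta\bar g(\cdot\mp L)\rangle&=\mp c_0c(W)c(\bar W)e^{-\frac{aL}{1\pm\beta}}\Big(1+O\big(|\beta|+e^{-\frac L{1\pm\beta}}\big)\Big).\label{cross}
\end{align}
\end{lem}
\begin{proof}
In \eqref{defG}, $\beta$ enters only through a translation by $\beta(m_1+m_2)$ in $\zeta$. Since $\langle\pz g,W\rangle=0$, Taylor's formula and \eqref{decW} give \eqref{self}.

For \eqref{cross}, take $\bar\zeta$ as a variable in place of $m_2$ in \eqref{defG}, so that $m_1+m_2=(\bar\zeta-\zeta+2m_1)/(1+\beta)$. Replace $\bar z$ by $\sqrt{1-e^{-2m_1}}\,\omega$, and extend the integral to the region $m_2<0$. Each operation changes $\bar g(\bar\zeta,\bar z)\un_{m_2>0}$ by at most $Ce^{-(a+2)|\bar\zeta|}e^{-m_2}$, and $e^{-m_2}\le e^{(\zeta-\bar\zeta)/(1+\beta)}$. Therefore, on all of $\Sigma$,
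\[
G_\beta\bar g=\gamma(\beta)e^{\frac{a\zeta}{1+\beta}}+O\big(e^{\frac{(a+1)\zeta}{1+\beta}}\big),
\]
with $\gamma$ smooth. Since $G_0\bar g=\bar W$, we have $\gamma(0)=c(\bar W)$. Translating by $L$ and pairing with $\pz g$ gives \eqref{cross} with the upper signs, with $a\langle g,e^{a\zeta}\rangle$ in place of $c_0c(W)$.

By symmetry of $G_0$, $\langle g,K(\cdot-L)\rangle=\langle f(K),W(\cdot+L)\rangle$. Multiplying by $e^{aL}$ and letting $L\to\infty$ shows that $a\langle g,e^{a\zeta}\rangle=c_0c(W)$, where $c_0=a\langle f(K),e^{-a\zeta}\rangle/c(K)>0$. The lower signs follow from the reflection $\zeta\mapsto-\zeta$, which exchanges $G_\beta$ and $G_{-\beta}$.
\end{proof}

\section{Construction of travelling chains of solitons}\label{secchain}
We fix $p\notin\mathcal P$ and $W^*$ as in Proposition \ref{propneg}. The goal of this section is the following.

\begin{prop}[Existence of travelling waves]\label{propTW}
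There are $\beta_n>0$ with $\beta_n\to0$, and solutions $V_n$ of \eqref{eqV} with $\beta=\beta_n$, such that $V_n\to K$ uniformly on compact subsets of $\Sigma$ and
\begin{equation}\label{decV}
|V_n|\le C\min\big(1,e^{-\frac{a\zeta}{1-\beta_n}}\big),\qquad|V_n|\le C_ne^{\frac{a\zeta}{1+\beta_n}},
\end{equation}
where $C$ is independent of $n$.
\end{prop}

\begin{proof}
Consider $k\ge2$ solitons taken from $\{\pm K,\pm W^*\}$, with frictions $\mu_1,\dots,\mu_k$ and tail coefficients $c_1,\dots,c_k$. We choose the signs so that $c_ic_{i+1}<0$ and $c_k>0$. Given $\beta>0$ and $\theta_1,\dots,\theta_{k-1}\in[1/M,M]$, we define the centers by
\begin{equation}\label{defL}
\zeta_k=0,\qquad L_i=\zeta_{i+1}-\zeta_i,\qquad c_0|c_ic_{i+1}|e^{-\frac{aL_i}{1+\beta}}=\beta\theta_i.
\end{equation}
Let $W_i$ be the $i$-th soliton translated to $\zeta_i$, and set $g_i=f(W_i)$ and $U=\sum_iW_i$. In Steps 1 and 2, $\beta$ is small in terms of $M$, and the constants depend on $M$ \emph{but not on $k$}. Step 3 chooses the chain, and Step 4 proves \eqref{decV}.

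\medskip
{\bf Step 1: Reduction to a finite-dimensional problem}

Let $e_i=e^{-a|\zeta-\zeta_i|}$, and let $\Sigma_j$ be the part of $\Sigma$ where the nearest center is $\zeta_j$. By \eqref{defL},
\begin{equation}\label{ee}
e_ie_j\le(C\beta)^{|i-j|}\mbox{ on }\Sigma,\qquad\rho_j\equiv\sum_{i\ne j}e_i\le C\min\Big(e_j,\frac\beta{e_j}\Big)\le C\sqrt\beta\mbox{ on }\Sigma_j.
\end{equation}
Hence $R=f(U)-\sum_ig_i$ satisfies, on $\Sigma_j$,
\begin{equation}\label{estR}
|R|\le C\beta e_j^{p-2},\qquad|R-f'(W_j)(U-W_j)|\le Ce_j^{p-2}\rho_j^2\le C\beta^2e_j^{p-4}.
\end{equation}
Since $f(U)$ is uniformly Lipschitz in $\zeta$, it follows that
\begin{equation}\label{resid}
\|G_\beta f(U)-U\|\le\|(G_\beta-G_0)f(U)\|+\|G_0R\|\le C\beta.
\end{equation}
On the space $X$ of continuous functions on $\Sigma$, radial in $z$ and vanishing at infinity, define
\[
\mathcal Mq=q-G_0(f'(U)q)+\sum_i\langle\pz g_i,q\rangle\pz W_i.
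\]

\begin{cl}[Uniform invertibility]
$\mathcal M$ is invertible and $\|\mathcal M^{-1}\|\le C$.
\end{cl}
\begin{proof}
By Lemma \ref{lemG}, $\mathcal M$ is a compact perturbation of the identity, so it suffices to show that $\|q\|\le C\|\mathcal Mq\|$. Otherwise there is a sequence of chains with $\beta\to0$, and of functions $q$ with $\|q\|=1$ and $\|\mathcal Mq\|\to0$.

Suppose that, for every $D$, $q$ tends to $0$ uniformly within distance $D$ of the centers. Then $\|f'(U)q\|$ and $\max_i|\langle\pz g_i,q\rangle|$ tend to $0$, and so does $\|q\|$, which is absurd. We can therefore translate a suitable center to $0$ and, by equicontinuity, extract a locally uniform limit $\phi\ne0$. It is bounded and satisfies
\[
\phi-G_0(f'(W)\phi)+\langle\pz f(W),\phi\rangle\pz W=0
\]
for some $W\in\{\pm K,\pm W^*\}$. Pair this with $\pz f(W)$. The first two terms cancel, because $G_0\pz f(W)=\pz W$. Since $\langle\pz f(W),\pz W\rangle>0$, we get $\langle\pz f(W),\phi\rangle=0$. By non-degeneracy $\phi$ is a multiple of $\pz W$, so $\phi=0$, a contradiction.
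\end{proof}

We look for $V=U+q$ such that
\begin{equation}\label{modeq}
V-G_\beta f(V)+\sum_i\langle\pz g_i,q\rangle\pz W_i=0,
\end{equation}
or equivalently
\[
\mathcal Mq=G_\beta f(U)-U+(G_\beta-G_0)(f'(U)q)+G_\beta\big(f(U+q)-f(U)-f'(U)q\big).
\]
By \eqref{resid} and item (ii) of Lemma \ref{lemG}, the contraction principle gives a solution with $\|q\|\le C\beta$, which depends continuously on $(\beta,\theta)$. By \eqref{ee}, the matrix $\langle\pz g_i,\pz W_j\rangle$ is diagonally dominant. Thus $V$ solves \eqref{eqV} as soon as
\[
E_i\equiv\langle\pz g_i,V-G_\beta f(V)\rangle=0\qquad\mbox{for }i=1,\dots,k.
\]

\medskip
{\bf Step 2: Expansion of the reduced equations}

We show that, with $\theta_0=\theta_k=0$,
\begin{equation}\label{red}
E_i=-\beta\big(\theta_i-(1-\delta)\theta_{i-1}+\mu_i+O(\beta)\big),\qquad\delta=2\beta\log\frac1\beta.
\end{equation}
Moving the translation by $\beta(m_1+m_2)$ onto $\pz g_i$, we have for every bounded $h$
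\begin{equation}\label{dual}
\langle\pz g_i,G_\beta h\rangle=\langle\pz W_i,h\rangle+O(\beta\|h\|).
\end{equation}
Apply this to $h=f(V)-\sum_jg_j=R+f'(U)q+O(\beta^2)$, whose norm is $O(\beta)$. Since $\langle\pz g_i,W_i\rangle=0$, we obtain
\begin{align*}
E_i=&-\sum_j\langle\pz g_i,G_\beta g_j\rangle-\langle\pz W_i,R-f'(W_i)(U-W_i)\rangle\\
&-\langle\pz W_i,(f'(U)-f'(W_i))q\rangle+O(\beta^2).
\end{align*}
We bound the integrands of the last two brackets with \eqref{ee} and \eqref{estR}:\\
- on $\Sigma_i$, both are at most $C\beta^2e_i^{p-3}$;\\
- on $\Sigma_j$ with $j\ne i$, the terms containing $R$ or $q$ are at most $C\beta e_ie_j^{p-2}\le C\beta(C\beta)^{|i-j|}e_j^{p-3}$;\\
- outside $\Sigma_i$, we have $|\pz g_i||U-W_i|\le C\beta e_i^{p-1}\le C\beta^2e_i^{p-3}$.\\
As $p>3$, both brackets are $O(\beta^2)$.

By \eqref{cross}, the terms with $|i-j|\ge2$ in the sum also add up to $O(\beta^2)$. The three remaining terms are given by Lemma \ref{lemint}, by \eqref{defL} and by
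\[
e^{-\frac{aL_i}{1-\beta}}=e^{-\frac{aL_i}{1+\beta}}\Big(\frac{\beta\theta_i}{c_0|c_ic_{i+1}|}\Big)^{\frac{2\beta}{1-\beta}}=e^{-\frac{aL_i}{1+\beta}}\big(1-\delta+O(\beta)\big).
\]
This proves \eqref{red}.

\medskip
{\bf Step 3: Choice of the chain and of its speed}

Let $h=\mu(K)$ and $h^*=-\mu(W^*)$, which are positive by \eqref{muK} and Proposition \ref{propneg}. Set $S_0=0$ and $S_i=-\mu_1-\dots-\mu_i$. Take a large integer $n$. For $i\le n$, we let the $i$-th soliton be $\pm W^*$ if $S_{i-1}<4h$, and $\pm K$ otherwise. There is then $i_0$, independent of $n$, such that $S_i=ih^*$ for $i\le i_0$ and $3h\le S_i\le4h+h^*$ for $i_0\le i\le n$. We next append copies of $\pm K$ until $S_i<2h$, and we stop. This gives $k=n+O(1)$ solitons, the last one being $K$, with
\[
h\le S_k<2h,\qquad S_i\ge S_k+h\quad\mbox{for }i_0\le i<k.
\]
For $\delta\ge0$, define $X_0=0$ and $X_i=(1-\delta)X_{i-1}-\mu_i$. In other words,
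\[
X_i=S_i-d_i,\qquad d_i=\delta\sum_{j<i}X_j.
\]
Consider the largest interval of values of $\delta$, starting at $0$, on which $X_1,\dots,X_{k-1}\ge0$ and $X_k\ge-h/2$. On this interval $0\le d_i\le d_k\le S_k+h/2$, so that $X_i\ge h/2$ for $i_0\le i<k$. It follows that $\delta(k-i_0)h/2\le d_k\le3h$, that is, $\delta\le C/k$. For $n$ large, this gives $X_i\ge h^*/2$ for $1\le i<i_0$. Thus, on the whole interval,
\[
m\equiv\tfrac12\min(h,h^*)\le X_i\le4h+h^*\qquad(1\le i<k).
\]
The interval therefore ends at some $\delta_2\le C/k$ where $X_k=-h/2$. Since $X_k\ge h$ at $\delta=0$, there is also $\delta_1\in(0,\delta_2)$ where $X_k=h/2$.

We now use Steps 1 and 2 on the box
\[
\delta=2\beta\log\tfrac1\beta\in[\delta_1,\delta_2],\qquad\theta_i-X_i(\delta)\in[-\tfrac m2,\tfrac m2]\quad(1\le i<k),
\]
where $\beta$ is the small root of the first relation. Here $M$ is independent of $n$, and $k\beta\le C/|\log\beta|\to0$ uniformly as $n\to\infty$. By \eqref{red},
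\[
F_i\equiv-\frac1\beta\sum_{j\le i}(1-\delta)^{i-j}E_j=\theta_i-X_i(\delta)+O(k\beta)\qquad(1\le i\le k).
\]
For $n$ large, each $F_i$ has opposite signs on one pair of opposite faces of the box (the faces $\delta=\delta_1,\delta_2$ for $i=k$). The Poincar\'e--Miranda theorem gives a common zero of the $F_i$, hence of the $E_i$. This defines $\beta_n$ and $V_n$. Since $W_k=K$ and $\|q\|\le C\beta_n$, the $V_n$ are uniformly bounded and converge to $K$ on compact sets.

\medskip
{\bf Step 4: Decay at infinity}

Let $\bar V(\zeta)=\sup_z|V_n(\zeta,z)|$. By Lemma \ref{lemG},
\begin{equation}\label{maj}
\bar V(\zeta)\le\int k_\beta(\bar\zeta-\zeta)\bar V(\bar\zeta)^pd\bar\zeta.
\end{equation}
For $\zeta\ge D\ge0$ we have $\bar V\le C(\beta+e^{-aD})$. By \eqref{maj}, the finite number $N_j=\sup\bar V\min(e^{a\zeta/2},j)$ satisfies
\[
N_j\le C(D)+C(\beta+e^{-aD})^{p-1}N_j.
\]
Fixing $D$ large and letting $j\to\infty$, we get $\bar V\le Ce^{-a\zeta/2}$ for all large $n$. As $p>3$, this gives $\int e^{a\zeta/(1-\beta)}\bar V^p\le C$, and \eqref{maj} yields the first bound in \eqref{decV}. Since $V_n\to0$ as $\zeta\to-\infty$, the same argument yields the second bound, with a constant depending on $n$. Proposition \ref{propTW} is proved.
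\end{proof}

\section{Blow-up behavior of the travelling waves}\label{secblow}
We prove Theorem \ref{th} in three parts. We first extend the travelling wave beyond the cone and solve a Cauchy problem. We then show that the solution cannot be continued much further. Finally, we read off the rate and the shape of the blow-up surface.

Let $u_n$ be given by \eqref{ansatz} and Proposition \ref{propTW}. We drop the index when $n$ is fixed. We write $J(P)$ for the closed backward solid light cone with vertex $P$, and set
\[
\varrho=|\xi|^{\frac1{1+\beta}}+|\eta|^{\frac1{1-\beta}},\qquad\CC_1=\CC\cap\{\varrho=1\}.
\]
The set $\CC_1$ is compact and $\varrho\circ\Phi_\lambda=\lambda\varrho$. The bounds \eqref{decV} become
\begin{equation}\label{bdu}
|u|\le C\min\big(\xi^{-\frac a{1+\beta}},\eta^{-\frac a{1-\beta}}\big)\le C\varrho^{-a}\quad\mbox{in }\CC.
\end{equation}

\medskip
{\bf Part 1: Extension across the light cone}

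For $P$ near $\CC_1$, we have
\begin{equation}\label{small}
\GG(\varrho^{-a-2})(P)\le C,\qquad\GG(\un_{\CC^c}\varrho^{-a-2})(P)\to0\ \mbox{ as }\ {\rm dist}(P,\CC_1)\to0.
\end{equation}
Indeed, with $h_1=\bar\xi-\xi$ and $h_2=\bar\eta-\eta$, the integrand in \eqref{kirch} is at most
\[
C\big(1+h_1^{1/(1+\beta)}+h_2^{1/(1-\beta)}\big)^{-a-2},
\]
which is integrable. If $P\in\CC$, almost every point of the backward light cone of $P$ is interior to $\CC$. The limit then follows by dominated convergence. Both expressions in \eqref{small} are invariant functions of $P$, and \eqref{small} also holds for $\beta=0$.

For $\varepsilon>0$, let
\[
\Lambda=\{|x|<\varepsilon-t\},\qquad\Lambda_0=\Lambda\cap\{t<-\tfrac12\},\qquad\Omega=\bigcup_{\lambda>0}\Phi_\lambda(\Lambda_0).
\]
The set $\Omega$ is open, contains $\CC$, and contains $J(P)$ whenever it contains $P$. A point of $\Lambda_0$ has $\varrho\ge1/4$, and falls in $\CC$ when $\xi$ and $\eta$ are increased by $\varepsilon$. Hence $\Omega\cap\{\varrho=1\}$ shrinks to $\CC_1$ as $\varepsilon\to0$. By \eqref{bdu} and \eqref{small}, for $\varepsilon$ small the map
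\[
v\mapsto\GG(\un_\CC f(u))+\GG(\un_{\Omega\setminus\CC}f(v))
\]
is a contraction on a ball of invariant functions on $\Omega\setminus\CC$, for the norm $\|\varrho^av\|_{L^\infty}$. This extends $u$ to an invariant solution of $u=\GG f(u)$ on $\Omega$, with $|u|\le C\varrho^{-a}$.

On the time sections of $\Lambda_0$ we have $\varrho\ge c|t|^{1/(1+\beta)}$, so that
\[
\|f(u(t))\|_{L^2}\le C|t|^{\frac32-\frac{a+2}{1+\beta}},\qquad\|f'(u(t))\|_{L^\infty}\le C|t|^{-\frac2{1+\beta}}.
\]
Both bounds are integrable at $-\infty$, because $a>1/2$ and $\beta$ is small. We apply the energy inequality in $\Lambda_0$ to $u$, then to $\nabla u$. It shows that $(u,\partial_tu)$ is continuous in time with values in $H^2\times H^1$ of the sections. In particular $u$ has a continuous representative on $\Omega$, for which $u=\GG f(u)$ holds everywhere.

We extend $(u,\partial_tu)(-1)$ from the ball $\{|x|<1+\varepsilon\}$ to compactly supported data in $H^2\times H^1(\R^3)$. Let $\bar u$ be the maximal solution with these data, defined for $-1\le t<T(x)$. It is continuous, by persistence of regularity. We continue it by $u$ in $\Lambda\cap\{t<-1\}$. By uniqueness in light cones,
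\begin{equation}\label{incl}
\Omega\cap\Lambda\subset\{t<T(x)\},\quad\bar u=u\mbox{ on }\Omega\cap\Lambda,\quad\bar u=\GG f(\bar u)\mbox{ on }\Lambda\cap\{t<T(x)\}.
\end{equation}

\medskip
{\bf Part 2: An obstruction to continuation}

The front soliton of the chain is close to the ODE solution $u_\infty=\kappa_0|t|^{-a}$, and this forces blow-up nearby. Let $P^*$ be the point $(\xi,\eta,x')=(-2,1,0)$, that is, $t=\frac12$ and $x=(\frac32,0,0)$. Let $J=J(P^*)$.

\begin{lem}[No continuation up to $P^*$]\label{lemno}
For $n$ large, there is no continuous $v$ on $J$ such that $v=\GG f(v)$ on $J$ and $v=u_n$ on $J\cap\Omega$.
\end{lem}
\begin{proof}
We start with a comparison principle, valid also for $\beta=0$. Let $P\in J$, and let $h\ge0$ be a Borel function on $J(P)$ which vanishes on $\CC$. Then
\begin{equation}\label{comp}
h\le C\varrho^{-a}\ \mbox{ and }\ h\le C\GG(\varrho^{-2}h)\ \mbox{ on }J(P)\quad\Longrightarrow\quad h=0.
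\end{equation}
Indeed, on $J$ we have $\varrho\ge1$ and $|x|\le2-t$. So the points of $J\cap\{t\le-D\}$, once moved to $\{\varrho=1\}$ by $\Phi_\lambda$, approach $\CC_1$ as $D\to\infty$. For $D$ large, \eqref{small} shows that the supremum of $\varrho^ah$ over $\{t\le-D\}$ is at most half of itself. Hence $h=0$ there, and Gronwall's lemma gives \eqref{comp}. The same observation shows that $J\setminus\Omega$ is bounded, so that any $v$ as in the statement satisfies $|v|\le C\varrho^{-a}$.

Suppose that such functions $v_n$ exist along a subsequence. On $Q=J\setminus\CC$,
\[
v_n=I_n+\GG(\un_Qf(v_n)),\qquad I_n=\GG(\un_\CC f(u_n)).
\]

{\it - Positivity.} By \eqref{decV}, $|f(u_n)|\le C(\eta(\xi+\eta))^{-1-a/2}$ in $\CC\cap\{\eta\ge1\}$, with $C$ independent of $n$. This bound is integrable in $(\xi,\eta)$. Also $u_n\to u_\infty$ in $\CC$, uniformly in $x'$ for fixed $\xi,\eta>0$. By \eqref{kirch}, $I_n$ converges to $I_\infty=\GG(\un_\CC u_\infty^p)$ uniformly on $\{\eta\ge1\}$.

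On the compact set $B=\{\eta=1,\ |\xi|\le2,\ |x'|\le2\}$, $I_\infty$ has a positive lower bound. Indeed, the contribution of the open cone is lower semicontinuous, and it is positive, as one sees by taking $\bar\xi$ large in \eqref{kirch}. Thus $I_n>0$ on $B$ for $n$ large.

On $Q$ we have $\xi\ge-2$, $\eta\ge1$ and $\xi\eta<|x'|^2\le(\xi+2)(\eta-1)$, whence $|\xi|\le2\eta$ and $|x'|\le2\eta$. So $\Phi_\lambda$ with $\lambda=\eta^{-1/(1-\beta)}$ sends each point of $Q$ into $B$. By invariance, $I_n>0$ on $Q$. Applying \eqref{comp} to $h=\un_Q\max(-v_n,0)$, we conclude that $v_n\ge0$ on $Q$.

{\it - Lower bound.} By Fatou's lemma, $v=\liminf v_n$ satisfies $v\ge I_\infty+\GG(\un_Qv^p)$ on $Q$. The function $u_\infty$ satisfies the corresponding equality on $Q\cap\{t<0\}$. Hence $h=\un_Q\max(u_\infty-v,0)$ obeys $h\le\GG(pu_\infty^{p-1}h)$ for $t<0$. By \eqref{comp} with $\beta=0$, we get $v\ge u_\infty$ on $Q\cap\{t<0\}$.

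{\it - Contradiction.} The point $t=0$, $x=(\frac32,0,0)$ is interior to $Q$. Take a smooth $\psi\ge0$, compactly supported in the interior of $Q$ and equal to $1$ near that point. By the lower bound and Fatou's lemma, $\int v_n^p\psi^{a+2}\to\infty$. But the equation and H\"older's inequality give
\[
\int v_n^p\psi^{a+2}=\int v_n(\partial_t^2-\Delta)\psi^{a+2}\le C\int v_n\psi^a\le C\Big(\int v_n^p\psi^{a+2}\Big)^{1/p},
\]
so these integrals are bounded.
\end{proof}

\medskip
{\bf Part 3: Conclusion of the proof of Theorem \ref{th}}

Fix $n$ large. Recall that time has been translated by $1$.

\smallskip
(iii) Let $\gamma=\frac{1+\beta}{1-\beta}$ and ${\bf e}=(1,0,0)$. For $\lambda$ small, $\Phi_\lambda(P^*)$ lies in $\Lambda$. It does not lie in $\{t<T(x)\}$, since otherwise $\lambda^a\bar u\circ\Phi_\lambda$ would contradict Lemma \ref{lemno}, by \eqref{incl}. At this point $x'=0$, $x_1\sim\frac12\lambda^{1-\beta}$ and $t+x_1=2\lambda^{1+\beta}$. Thus, for all small $r>0$,
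\[
T(r{\bf e})\le-r+Cr^\gamma.
\]
On the other hand, the point $P_*=(2+\frac\varepsilon2,-\frac\varepsilon2,0)$ is in $\Lambda_0$. By \eqref{incl}, $\Phi_\lambda(P_*)$ lies in $\{t<T(x)\}$ for $\lambda$ small. At this point $x_1\sim-\frac\varepsilon4\lambda^{1-\beta}$ and $t+x_1=O(\lambda^{1+\beta})$, so that
\[
T(-r{\bf e})\ge r-Cr^\gamma.
\]
Since $T$ is $1$-Lipschitz and $|x\mp r{\bf e}|\le r\mp x_1+|x|^2/r$, these two bounds give
\[
|T(x)+x_1|\le Cr^\gamma+|x|^2/r.
\]
The choice $r=|x|^{1-\beta}$ proves (iii).

\smallskip
(ii) We have $\xi=e^{-s}(1-y_1)$ and $\eta=e^{-s}(1+y_1)$. The two assertions are then \eqref{ansatz} and \eqref{bdu}.

\smallskip
(i) For $-1\le t<0$, let $\lambda=|t|^{1/(1-\beta)}$. In the cone $\max(\xi,\eta)\ge|t|$, so $\varrho\ge\lambda$, and \eqref{bdu} gives the upper bound.

The function $\xi\mapsto u(\xi,2,0)$ tends to $0$ at infinity, and is not identically zero since $V(0,0)\neq0$. Choose $0<\xi_1<\xi_2$ where it takes different values. For $\xi\in[\xi_1,\xi_2]$, $|z|\le c$ with $c$ small, and $t$ close to $0$, the point
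\[
\Phi_\lambda(\xi,2-\lambda^{2\beta}\xi,z)
\]
lies in the section of $\CC$ at time $t$. These points form segments of length $C\lambda^{1+\beta}$ parallel to the $x_1$ axis, over a disc of radius $c\lambda$. By invariance and continuity, $u$ varies by at least $c\lambda^{-a}$ along each segment. This gives the lower bound on $\|u(t)\|_{L^\infty}$. By the Cauchy--Schwarz inequality, it also gives
\[
\int_{|x|<|t|}|\partial_{x_1}u|^2dx\ge c\lambda^{-2a}\lambda^2\lambda^{-1-\beta}=c\lambda^{-2a}|t|.
\]
By \eqref{defw}, this means that $\|\nabla w_0(s)\|_{L^2(|y|<1)}\ge c(|t|/\lambda)^a=ce^{\frac{a\beta}{1-\beta}s}$. Theorem \ref{th} is proved. \qed

\appendix
\section{Radial self-similar profiles}\label{app}
We prove Proposition \ref{propneg}. After setting up the ODE, we show that profiles with a given number of zeros are non-degenerate for $p$ near $5$. We then continue this property in $p$, and finally compute the sign of the friction.

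\subsection{The profile equation}
Recall that $b=1-a$, and set $\epsilon=2a-1\in(0,1)$. With $\rho=|y|$, a profile solves
\[
(1-\rho^2)w''+\Big(\frac2\rho-2(a+1)\rho\Big)w'-a(a+1)w+f(w)=0.
\]
In this appendix $x>0$ is a real variable, defined by $\rho=1/\cosh x$. The function $Y(x)=\rho^aw(\rho)$ satisfies
\begin{equation}\label{eqY}
Y''+\epsilon\coth x\,Y'-abY+f(Y)=0.
\end{equation}
On spherical harmonics of degree $\ell$, the linearized equation becomes
\begin{equation}\label{eqphi}
\varphi''+\epsilon\coth x\,\varphi'-\big(ab+\ell(\ell+1)\big)\varphi+f'(Y)\varphi=0.
\end{equation}
For $c>0$, let $Y_c$ correspond to the solution which is regular at $\rho=0$ with $w(0)=c$. Its energy
\[
H=\tfrac12Y'^2+\mathcal V(Y),\qquad\mathcal V(Y)=\frac{|Y|^{p+1}}{p+1}-\frac{ab}2Y^2\ge-1,
\]
tends to $0$ at infinity and satisfies $H'=-\epsilon\coth x\,Y'^2$. Therefore
\begin{equation}\label{mono}
H>0,\qquad H\mbox{ decreases},\qquad(H+1)\sinh^{2\epsilon}x\mbox{ increases}.
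\end{equation}
The flux $Z=\sinh^\epsilon x\,Y'$ is thus bounded near $0$. The system
\[
Y'=Z\sinh^{-\epsilon}x,\qquad Z'=(abY-f(Y))\sinh^\epsilon x
\]
has integrable coefficients, so $(Y,Z)$ extends continuously to $x=0$ and never vanishes. Put $\Pi(c,p)=Z(0)$. If $\Pi=0$, then $Y(0)\ne0$, and by uniqueness $Y$ is the even analytic solution near $0$. Profiles therefore correspond, up to sign, to the zeros of $\Pi$. For a profile we set $A=|Y(0)|=|w(1)|$. By \eqref{mono}, $|Y|\le A$.

Let $\varphi_\ell\sim\rho^{a+\ell}$ be the solution of \eqref{eqphi} which decays as $x\to\infty$. Let $D_\ell(c,p)$ be the limit of $\sinh^\epsilon x\,\varphi_\ell'$ at $x=0$. Note that $D_0=\partial_c\Pi$. Multiplying \eqref{eqphi} by $\varphi_\ell\sinh^\epsilon x$ and integrating, we see that for a profile
\begin{equation}\label{highl}
D_\ell\ne0\quad\mbox{whenever}\quad\ell(\ell+1)\ge pA^{p-1}.
\end{equation}

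\begin{lem}[A criterion for non-degeneracy]\label{lemcrit}
If $D_\ell\ne0$ for all $\ell\ne1$, the corresponding soliton is non-degenerate. This is the case for $K$.
\end{lem}
\begin{proof}
Let $\phi=G_0(f'(W)\phi)$ be bounded. Since $f'(W)\le Ce^{-2|\zeta|}$, Lemma \ref{lemG} gives $|\phi|\le Ce^{-a|\zeta|}$. Hence $\sigma^{-a}\phi=|t|^{-a}\psi(y)$ with $\psi$ bounded, and this function equals $\GG(|t|^{-a-2}f'(w)\psi)$. As in Part 1 of Section \ref{secblow}, the energy inequality gives $\psi\in H^1(|y|<1)$.

The component of degree $\ell$ of $\psi$ is bounded at the origin, so its radial part is a multiple of $\rho^{-a}\varphi_\ell$. If $D_\ell\ne0$, the derivative of $\rho^{-a}\varphi_\ell$ has size $(1-\rho)^{-a}$ near $\rho=1$, and is not in $L^2$. Only $\ell=1$ remains. Since $\psi$ is axisymmetric, the kernel has dimension at most one, and it contains $\pz W$.

For $w=\kappa_0$, the linearized equation is Jacobi's equation in the variable $\rho^2$. A solution regular at both ends is a polynomial in $\rho$, of degree $j\in\ell+2\mathbb N$ with $j(j+2a+1)=2a+2$. This forces $j=\ell=1$.
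\end{proof}

\subsection{Non-degeneracy}
\begin{lem}[Non-degeneracy near the Sobolev power]\label{lem5}
For each $n\ge1$ there is $p_n<5$ such that, for $p\in(p_n,5)$, every profile with $n$ zeros has $D_\ell\ne0$ for all $\ell\ne1$.
\end{lem}
\begin{proof}
Take a sequence of such profiles with $p\to5$, so that $\epsilon\to0$. We may assume that $Y(0)=A$. We use
\begin{equation}\label{intY}
Y'(x)=\sinh^{-\epsilon}x\int_0^x(abY-f(Y))\sinh^\epsilon.
\end{equation}
If $A\to\infty$ along a subsequence, then $A^{-1}Y(A^{-1/a}\cdot)$ converges locally to a nonzero solution of $Y''+Y^5=0$. If $H(0)$ has a finite positive limit, then $Y$ converges locally to a solution of $Y''-\frac14Y+Y^5=0$ with positive energy. In both cases the limit changes sign infinitely often, which is impossible. Hence $H(0)\to0$. As $H(0)>0$, this means that $A^{p-1}\to\frac34$. Then $pA^{p-1}\to\frac{15}4<6$, and \eqref{highl} settles the case $\ell\ge2$.

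Suppose that $D_0=0$, and normalize $\varphi=\varphi_0$ by $\varphi(0)=1$. Differentiating \eqref{eqY}, we find
\[
\big[\sinh^\epsilon x\,(\varphi Y''-\varphi'Y')\big]'=\epsilon\sinh^{\epsilon-2}x\,\varphi Y'.
\]
The bracket vanishes at $0$ and at infinity, so
\begin{equation}\label{wr}
\int_0^\infty\varphi Y'\sinh^{\epsilon-2}x\,dx=0.
\end{equation}
For $p$ near $5$ we have $|ab-f'(Y)|\le3.6$. Thus $|\varphi'(x)|\le3.6\int_0^x|\varphi|$, which gives $|\varphi|\le e^{1.9x}$. Since $Y'$ is uniformly bounded, the part $x\ge1$ of \eqref{wr} stays bounded. On $[0,1]$ we have, uniformly, $\varphi=1+O(x^2)$ and $Y'=Y''(0)x+O(x^3)$. That part therefore equals $Y''(0)/\epsilon+O(1)$. But $Y''(0)=(abA-A^p)/(1+\epsilon)$ has a nonzero limit, which contradicts \eqref{wr}.
\end{proof}

\begin{lem}[Continuation in $p$]\label{lemcont}
For each $n\ge1$, and all $p$ outside a set with no accumulation point in $(3,5)$, there is a profile with $n$ zeros such that $D_\ell\ne0$ for all $\ell\ne1$.
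\end{lem}
\begin{proof}
{\bf Step 1: Shooting.} Let $\Theta(c,p)$ be the polar angle of $(Y_c,Z_c)$ at $x=0$, followed continuously from large $x$, where we take it in $(-\frac\pi2,0)$. It is continuous on the strip $(0,\infty)\times(3,5)$. As $x$ decreases, the angle increases through $\frac\pi2+\pi\mathbb Z$ at each zero of $Y_c$. So the profiles with $n$ zeros and $w(0)>0$ form the closed set $\mathcal Z=\{\Theta=n\pi\}$.

For $c$ small, $Y_c$ is small, hence positive and decreasing, and $\Theta<0$. As $c\to\infty$, $c^{-1}w(c^{-1/a}y)$ converges locally to the regular radial solution of $\Delta U+f(U)=0$ in $\R^3$ with $U(0)=1$. For $p<5$, this solution has infinitely many zeros (Fowler \cite{F}), so $\Theta\to\infty$. Both facts hold locally uniformly in $p$. Thus $\mathcal Z$ is compact above each compact interval of values of $p$.

\smallskip
{\bf Step 2: Analyticity.} Near a point of $\mathcal Z$, the functions $\Pi$ and $D_\ell$ are real analytic in $(c,p)$. To see this, follow the system \eqref{eqY}--\eqref{eqphi} through finitely many pieces. On a piece where $w\ne0$, including the two ends, it is a Volterra system which is holomorphic in the unknowns and in $p$. Across a zero of $Y$, which is simple, take $Y$ as the independent variable on a fixed small interval. The system is then continuous in $Y$, and holomorphic in the other unknowns and in $p$. In each case Picard's iteration gives analytic dependence.

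By \eqref{highl}, locally only finitely many $D_\ell$ can vanish on $\mathcal Z$. So $\mathcal Z$ and
\[
\mathcal Z'=\{(c,p)\in\mathcal Z\;|\;D_\ell=0\mbox{ for some }\ell\ne1\}
\]
are closed analytic subsets of the strip. They have empty interior, since the strip is connected and differs from $\mathcal Z$.

\smallskip
{\bf Step 3: A parity argument.} By Puiseux's theorem, a real analytic subset of the plane with empty interior is a locally finite graph with analytic edges, in which every vertex has even degree (see also Sullivan \cite{Su}). Over a compact interval of values of $p$, the function $p$ is constant or piecewise strictly monotone on each edge. Hence, outside a set of $p$ with no accumulation point in $(3,5)$, the fibers of $\mathcal Z$ and $\mathcal Z'$ are finite, and the graphs cross them transversally. A finite graph has an even number of vertices of odd degree. Applying this between two such fibers, we see that the parity of the number of points in a fiber is independent of $p$, for $\mathcal Z$ and for $\mathcal Z'$.

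Take $p$ close to $5$. By Lemma \ref{lem5}, the fiber of $\mathcal Z'$ is empty. Moreover $D_0=\partial_c\Pi\ne0$ on the fiber of $\mathcal Z$, so the zeros of $\Theta(\cdot,p)-n\pi$ are simple. By Step 1, their number is odd. Thus, for every non-exceptional $p$, the fiber of $\mathcal Z$ is odd and that of $\mathcal Z'$ is even. They are different, which proves the lemma.
\end{proof}

\subsection{Sign of the friction}
\begin{lem}[Profiles with many zeros have negative friction]\label{lemfric}
For each compact $I\subset(3,5)$ there is $n$ such that, for $p\in I$, every profile with $n$ zeros has $\mu(W)<0$.
\end{lem}
\begin{proof}
All constants are uniform for $p\in I$. Between two zeros of $Y$, since $H>0$, $|Y|$ runs through the whole interval where $\mathcal V<0$, with $Y'^2\ge-2\mathcal V(Y)$. So $H$ drops by a fixed amount between two zeros. It follows that $A\to\infty$ as $n\to\infty$, and it is enough to show that $\mu(W)<0$ for $A$ large.

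\smallskip
{\bf Step 1: A formula for the friction.} We use the notation of \eqref{hyp}. Let $r$ be the distance to the origin of $\mathbb H^3$, so that $|y|=\tanh r$ and $\sinh r\sinh x=1$. The function
\[
v=(1-|z|^2)^{a/2}W=Y\sinh^{-a}r
\]
is radial, and $\tilde g=f(v)$ for $g=f(W)$. Differentiating \eqref{defG} in $\beta$ replaces $g$ by $\pz g$ and inserts the factor
\[
m_1+m_2=\log\frac{\bar\sigma}\sigma=d+\tfrac12\log(1-|z|^2)-\tfrac12\log(1-|\bar z|^2).
\]
The two logarithms give absolutely convergent integrals, which cancel by symmetry. Therefore
\[
\mu(W)=\frac d{d\nu}\iint\pz\tilde g(q)\,\Gamma_\nu(d)\,\pz\tilde g(\bar q)\,dq\,d\bar q\,\Big|_{\nu=b}.
\]
For $\nu$ near $b$, the convolution $v_\nu=\Gamma_\nu*\tilde g$ is radial and solves $-\Delta v_\nu=\tilde g+(1-\nu^2)v_\nu$ on $\mathbb H^3$, with $v_b=v$. The field $\pz$ generates isometries, and $\pz r=y_1/|y|$. So the double integral equals
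\[
\int\pz\tilde g\,\pz v_\nu=\frac13\int\nabla\tilde g\cdot\nabla v_\nu=\frac13\Big(\int\tilde g^2+(1-\nu^2)Q(\nu)\Big),\qquad Q(\nu)=\int\tilde gv_\nu.
\]
We conclude that
\begin{equation}\label{mu}
3\mu(W)=(1-b^2)Q'(b)-2bQ(b).
\end{equation}

\smallskip
{\bf Step 2: Upper bound on $Q'(b)$.} Let $\psi_\nu=v_\nu\sinh r$ and $F=\tilde g\sinh r$. Then $-\psi_\nu''+\nu^2\psi_\nu=F$ and $\psi_\nu(0)=0$. Averaging $\Gamma_\nu$ over spheres gives
\[
\psi_\nu(r)=\alpha(\nu)e^{\nu r}+\frac1\nu\int_r^\infty\sinh(\nu(r-\bar r))F(\bar r)d\bar r,\qquad\alpha(\nu)=\frac1\nu\int_0^\infty\sinh(\nu\bar r)F(\bar r)d\bar r.
\]
For $r\ge1$ we have $|F|\le CA^pe^{-(a+1)r}$. The same bound holds for $\psi_\nu-\alpha(\nu)e^{\nu r}$, and for its derivatives $\partial_r$, $\partial_\nu$ and $\partial_r\partial_\nu$.

At $\nu=b$, write $\psi=\psi_b$, $\alpha=\alpha(b)$ and $\dot\psi=\partial_\nu\psi_\nu$, so that $-\dot\psi''+b^2\dot\psi=-2b\psi$. Two integrations by parts give
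\[
\frac{Q'(b)}{4\pi}=\int_0^\infty\dot\psi F\,dr=\lim_{D\to\infty}\Big(\alpha^2e^{2bD}-2b\int_0^D\psi^2dr\Big).
\]
We have $|\psi|\le Ae^{br}$ and $|\alpha|\le A$. Defining $r_0$ by $e^{ar_0}=A$, we obtain
\begin{equation}\label{Qprime}
\begin{aligned}
\frac{Q'(b)}{4\pi}&\le\alpha^2e^{2br_0}+2b\int_{r_0}^\infty|\psi^2-\alpha^2e^{2br}|dr\\
&\le A^2e^{2br_0}+CA^{p+1}e^{-2ar_0}\le CA^{p-1}.
\end{aligned}
\end{equation}

\smallskip
{\bf Step 3: Lower bound on $Q(b)$.} Changing variables, then multiplying \eqref{eqY} by $Y\sinh^\epsilon x$ and using \eqref{mono}, we find
\[
\frac{Q(b)}{4\pi}=\int_0^\infty|Y|^{p+1}\sinh^\epsilon x\,dx=\int_0^\infty(Y'^2+abY^2)\sinh^\epsilon x\,dx\ge\int_0^\infty H\sinh^\epsilon x\,dx\ge cH(1).
\]
By \eqref{intY}, $|Y'|\le CA^px$. Hence $|Y|\ge A/2$ and $H\ge cA^{p+1}$ at $x=c'A^{-1/a}$, for a small constant $c'$. The last property in \eqref{mono} then gives
\[
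H(1)+1\ge cA^{p+1-2\epsilon/a}=cA^{2p-4}.
\]
Together with \eqref{mu} and \eqref{Qprime}, this yields
\[
3\mu(W)\le CA^{p-1}-cA^{2p-4}.
\]
Since $2p-4>p-1$ exactly when $p>3$, the right-hand side is negative for $A$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propneg}]
The soliton $K$ is non-degenerate by Lemma \ref{lemcrit}. Let $\mathcal P$ be the set of $p\in(3,5)$ for which no non-degenerate soliton has negative friction. Given a compact $I\subset(3,5)$, choose $n$ by Lemma \ref{lemfric}. Lemmas \ref{lemcont} and \ref{lemcrit} then show that $\mathcal P\cap I$ is finite.
\end{proof}

\end{document}
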